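\documentclass[a4paper,12pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumption}
\newtheorem{notation}{Notation}

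\title{Instability of multi-pulse gravity--capillary solitary water waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the two-dimensional Euler equations with a free surface, finite depth, gravity and surface tension. For Bond number near $1/3$ and Froude number near $1$, Buffoni, Groves and Toland found infinitely many solitary waves that resemble several copies of a primary wave of depression. We prove that these waves are spectrally unstable whenever the copies are well separated. The number of troughs is arbitrary, and no symmetry or relation between the distances is assumed. The result includes the waves that the classical interaction theory predicts to be stable. We distinguish two cases according to the signs of the interaction coefficients. In the first one, the leading-order interaction is already unstable. In the second one, the relative oscillations of the troughs have negative energy, and a conservation law of Galilean origin shows that at least one of them radiates long waves and grows.
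\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the stability of solitary water waves with several troughs. General accounts of the water wave problem and of its traveling waves can be found in \cite{Lan,Survey}.

Buffoni, Groves and Toland \cite{BGT} showed that, in a region of parameters near Bond number $1/3$ and Froude number $1$, there are infinitely many solitary waves with the same speed. One of them, the primary wave, has a single deep trough and oscillating tails. The others resemble several copies of it, locked together by their tails. We call them \emph{multi-pulses}. Their construction uses a center manifold reduction and the study of a fourth-order equation in \cite{AT,BCT}.

For the Euler equations, the stability theory of solitary waves has concentrated on single pulses. It includes conditional orbital stability with surface tension \cite{Mie,Buf}, linear stability of small gravity waves \cite{PegoSun}, instability of some large ones \cite{Lin}, and transverse instability \cite{RT}. To our knowledge, the stability of the multi-pulses of \cite{BGT} under two-dimensional perturbations has not been decided, even for two troughs.

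The closest results concern the fifth-order Korteweg--de Vries equation, which models this regime. The interaction theory of \cite{GO} treats the pulses as particles. It predicts that double pulses are alternately unstable and stable as their distance increases \cite{BC}. Chugunova and Pelinovsky \cite{CP} showed that the corresponding small eigenvalues are alternately real and, at leading order, imaginary with negative Krein signature, and they concluded that the second family is spectrally stable. However, the essential spectrum fills the imaginary axis, and Parker and Sandstede \cite{PS} regard the stability of that family on the line as open. On periodic domains they found short windows of periods in which it is unstable.

We answer the question for well-separated multi-pulses of the Euler equations, and the answer is not the one given by the particle picture: all of them are spectrally unstable. The proof applies to any primary wave that satisfies a few explicit conditions. We verify these conditions in the regime of \cite{BGT}.

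One half of the argument deals with configurations that are unstable at leading order. It uses a Lyapunov--Schmidt reduction in the spirit of \cite{San,CP}, continued analytically across the essential spectrum as the Evans function is in \cite{PW}.

In the other half the pulses oscillate about their equilibrium positions with negative energy. It is a classical idea that such an oscillation grows if it is coupled to radiation, see \cite{HBW,CPV}. The difficulty is to prove that the coupling is not zero, because the long waves emitted by the different pulses cancel at leading order. We do not compute this coupling. We observe instead that an oscillation which does not radiate must annihilate a linear functional associated with the center of mass, one of the conserved quantities in \cite{BO}. Evaluating this functional is a steady problem, which comes down to knowing how the distances between the troughs vary with the speed.

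The result is linear. We do not prove nonlinear instability, and the separation that we require depends on the number of troughs.

Section~\ref{s:frame} introduces the equations and states the theorems. Section~\ref{s:steady} studies the steady interaction between pulses, and Section~\ref{s:spec} the spectral problem. Two appendices contain the weighted elliptic estimates and the analysis of the primary wave.

\section{Framework and main results}\label{s:frame}

\subsection{The water wave system}

We normalize depth and gravity to $1$ and denote the Bond number by $\beta>0$. The fluid occupies $\{-1<y<\eta(t,x)\}$ and the flow is irrotational. The unknown is $U=(\eta,u)$, where $u$ is the $x$-derivative of the trace of the velocity potential on the surface. Let $K(\eta)u$ be the trace on $y=\eta$ of the stream function, which solves
\begin{equation}\label{stream}
\Psi_{xx}+\Psi_{yy}=0,\qquad \Psi|_{y=-1}=0,\qquad (\Psi_y-\eta_x\Psi_x)|_{y=\eta}=u .
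\end{equation}
The Zakharov--Craig--Sulem system \cite{Lan} then reads
\begin{equation}\label{ww}
\p_tU=-\p_xB\nabla H(U),\qquad B=\begin{pmatrix}0&1\\1&0\end{pmatrix},
\end{equation}
where $H=\int\frac12uK(\eta)u+\frac12\eta^2+\beta(\sqrt{1+\eta_x^2}-1)\,\dd x$ and
\[
\nabla H(U)=\Bigg(\eta-\beta\Big(\frac{\eta_x}{\sqrt{1+\eta_x^2}}\Big)_x+\frac{u^2}2-\frac{\big(\eta_xu-(K(\eta)u)_x\big)^2}{2(1+\eta_x^2)},\ K(\eta)u\Bigg).
\]
Primes denote $x$-derivatives, dots denote derivatives with respect to the speed, and $\ip fg=\int_\R f\cdot g\,\dd x$ is bilinear.

\begin{notation}
A \emph{weight of slope $\ell$} is a positive function $\omega$ such that $\ln\omega$ is $\ell$-Lipschitz. For non-integer $s>0$ we set
\[
\|f\|_{s,\omega}=\sup_x\ \omega(x)^{-1}\|f\|_{C^s([x-1,x+1])}.
\]
We write $C^s_\omega$ for the corresponding space, $\cX_\omega=C^{s+2}_\omega\times C^s_\omega$ and $\cY_\omega=C^s_\omega\times C^{s+1}_\omega$.
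\end{notation}

\subsection{Solitary waves}

A solitary wave of speed $c$ is a solution $U(x-ct)$ whose profile tends to zero at infinity and satisfies $\nabla H(U)=cBU$. We write this equation as
\begin{equation}\label{steady}
\cL_\infty U=\cN(U),
\end{equation}
where $\cN$ vanishes to second order at $0$ and does not depend on $c$. The operator $\cL_\infty$ multiplies $e^{px}$ by the matrix
\[
\cL_\infty(p)=\begin{pmatrix}1-\beta p^2&-c\\-c&\frac{\tan p}p\end{pmatrix},\qquad
\det\cL_\infty(p)=\Delta(p)-c^2,\qquad \Delta(p)=(1-\beta p^2)\frac{\tan p}p .
\]
Since $\cN$ is the gradient of a translation-invariant functional, $\dd\cN(Y)$ is symmetric, $\dd\cN(Y)Y'=\cN(Y)'$, and $\ip{\cN(Y)}{Y'}=0$ for every smooth exponentially decaying $Y$.

Let $\cL=\cL_\infty-\dd\cN(U)$. We say that $U$ is \emph{spectrally unstable} if the linearized problem
\begin{equation}\label{evp}
\lambda V=-\p_xB\cL V
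\end{equation}
has, for some $\lambda$ with $\re\lambda>0$, a nonzero smooth solution that decays exponentially with all its derivatives. Translation and Galilean invariance give
\begin{equation}\label{sym}
\cL U'=0,\qquad \cL(0,1)=BU+(-c,1).
\end{equation}
The second identity follows from the formula for $\nabla H$ and from $K(\eta)1=1+\eta$.

We now describe the primary wave $Q_c$. We denote its elevation by $q_c$, its mass by $m(c)=\int q_c$, and its impulse by $I(c)=\frac12\ip{BQ_c}{Q_c}$.

\begin{assumption}\label{A}
The Bond number is fixed, $\cC\subset(0,1)$ is a compact interval, and $(Q_c)_{c\in\cC}$ is a family of even solitary waves with $q_c>-1$. It is of class $C^1$ with values in $\cX_\omega$, for $s=1/2$ and some exponentially decaying weight $\omega$. There is $b>0$ such that the following holds for all $c\in\cC$.
\begin{enumerate}[label=(\roman*)]
\item The zeros of $\Delta-c^2$ in $|\re p|\le b$, counted with multiplicity, are $\pm\alpha\pm ik$ with $\alpha>0$ and $k\ge0$. Moreover $3\alpha<b$ and $b\,(1+\sup q_c)<\pi/2$.
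\item The exponentially decaying elements of the kernel of $\cL_\infty-\dd\cN(Q_c)$ are the multiples of $Q_c'$.
\item $\dot I<0$.
\item For $z=-\alpha+ik$ we have $(c,\,1-\beta z^2)\cdot\int e^{zx}\cN(Q_c)\,\dd x\ne0$.
\item $2k^2\dot m-m\,\p_c(k^2)\ne0$.
\end{enumerate}
\end{assumption}

By (i), $\cL_\infty(p)$ is positive definite for imaginary $p$, and $\alpha$ and $k^2$ are analytic in $c$, also where $k=0$. Condition (iii) is the sign associated with stable waves of depression. Condition (iv) says that the leading term in the tail of $Q_c$ is present. When $k>0$, condition (v) says that $m/k$ has nonzero derivative.

\begin{definition}
An \emph{$(N,\delta)$-pulse} is a solitary wave $U$ of speed $c\in\cC$, with $k(c)>0$, for which there are points $x_1<\dots<x_N$ such that
\[
x_{j+1}-x_j\ge\frac1\delta,\qquad \Big\|U-\sum_{i=1}^NQ_c(\cdot-x_i)\Big\|_{C^3(\R)}\le\delta .
\]
\end{definition}

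\subsection{Main results and strategy of proof}

\begin{theorem}\label{t:gen}
Under Assumption~\ref{A}, for every $N\ge2$ there is $\delta>0$ such that every $(N,\delta)$-pulse is spectrally unstable.
\end{theorem}

The regime of \cite{BGT} can be parametrized by
\begin{equation}\label{param}
\beta=\frac13+\frac{2\ve^2}{45},\qquad c^2=1-\frac{\kappa\ve^4}{45},\qquad \eta(x)=-\frac{2\ve^4}{135}\,v(\ve x),
\end{equation}
with $\ve$ small and $\kappa$ slightly larger than $1$. At leading order
\begin{equation}\label{ode}
v''''-2v''+\kappa v=v^2 .
\end{equation}
For $\kappa=1$ this equation has a unique homoclinic orbit \cite{AT,BCT}, from which the primary wave is obtained. The multi-pulses come from a Smale horseshoe near the primary orbit \cite{BGT}, which provides $(N,\delta)$-pulses for all $N$ and $\delta$.

\begin{theorem}\label{t:main}
There are $\ve_0>0$, $\kappa_0>1$ and a function $\kappa_*(\ve)=1+O(\ve^2)$ with the following property. For $0<\ve<\ve_0$, the primary wave of depression satisfies Assumption~\ref{A} on the interval of speeds given by \eqref{param} and $\kappa_*(\ve)\le\kappa\le\kappa_0$, with $k>0$ exactly when $\kappa>\kappa_*(\ve)$. Hence, for every $N\ge2$, there is $\delta=\delta(N,\ve)>0$ such that all $(N,\delta)$-pulses with $\kappa_*(\ve)<\kappa\le\kappa_0$ are spectrally unstable solutions of \eqref{ww}.
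\end{theorem}

We will see that $x_{j+1}-x_j=n_j\pi/k+O(1)$ for some integers $n_j\ge1$. No condition is imposed on their parities or their ratios. Moreover $\delta$ is uniform as $\kappa\downarrow\kappa_*$, where $\pi/k\to\infty$. Near that boundary the separation condition therefore holds for all values of the $n_j$.

Theorem~\ref{t:main} follows from Theorem~\ref{t:gen} and Appendix~\ref{a:primary}. To prove Theorem~\ref{t:gen}, it suffices to show that any sequence of $(N,\delta)$-pulses with $\delta\to0$ contains an unstable wave. In Proposition~\ref{p:gap} we attach a nonzero stiffness $\sigma_j$ to each gap. We then reduce \eqref{evp}, for small $\lambda$, to a matrix problem for the relative displacements across the gaps that are comparable with the largest one. If one of these has $\sigma_j>0$, Proposition~\ref{p:pos} gives instability. The remaining case is settled by Proposition~\ref{p:neg}.

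\section{Asymptotic expansion of the interaction}\label{s:steady}

\subsection{Weighted estimates}

We start with the estimates that express the almost local character of the equations. They are proved in Appendix~\ref{a:local}.

\begin{lemma}\label{l:local}
Let $U$ range over a bounded subset of $\cX_1$, with $0<h_0\le1+\eta\le h_1$ and $bh_1<\pi/2$. The following bounds are uniform in $U$ and in the weights.
\begin{enumerate}[label=(\alph*)]
\item If $1\le n\le3$ and the slopes of $\omega_1,\dots,\omega_n$ add up to at most $b$, then
\[
\|\dd^n\cN(U)[V_1,\dots,V_n]\|_{\cY_{\omega_1\cdots\omega_n}}\lesssim\prod_i\|V_i\|_{\cX_{\omega_i}} .
\]
\item If $\omega$ has slope at most $b$, then $\|V\|_{\cX_\omega}\lesssim\|(\cL_\infty-\dd\cN(U))V\|_{\cY_\omega}+\sup|V|/\omega$.
\item If the slope of $\omega$ is at most a fixed number smaller than $\alpha$, then $\cL_\infty:\cX_\omega\to\cY_\omega$ has a bounded inverse.
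\end{enumerate}
\end{lemma}

\begin{notation}\label{n:seq}
Until the end of Section~\ref{s:spec}, $U$ runs through a sequence of $(N,\delta)$-pulses with $\delta\to0$. We omit the index and discard finitely many terms when needed. We set
\[
x_1=0,\qquad d_j=x_{j+1}-x_j,\qquad D=\max_{1\le j<N}d_j,\qquad w(x)=e^{-\dist(x,\{x_1,\dots,x_N\})},\qquad \Gamma=-\frac{\dot k}k .
\]
After extraction, $c\to c_\infty$ and each $d_j/D$ converges. We write $Q=Q_{c_\infty}$, $\alpha_\infty=\alpha(c_\infty)$ and $\cL_Q$ for the operator $\cL$ at $Q$. The case $k(c_\infty)=0$ is allowed.

For functions, $f=O(\omega)$ means that $\|f\|_{s,\omega}$ is bounded along the sequence, for each $s$ that we use. Estimates containing the letter $\nu$ hold for every fixed $\nu\in(0.9\,\alpha_\infty,\alpha_\infty)$. In particular, powers of $d_j$ can be absorbed in $O(e^{-\nu d_j})$.
\end{notation}

\begin{lemma}\label{l:decay}
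We have $U=O(w^\nu)$ and $\cN(U)=O(w^{2\nu})$. Moreover $U(\cdot+x_i)\to Q$ locally, with all derivatives.
\end{lemma}

\begin{proof}
The profile equation gives $u=cK(\eta)^{-1}\eta$ and expresses $\eta''$ as a smooth function of $(\eta,\eta',u)$. By induction $U$ is bounded in every $C^s$, and the convergence follows.

Take $s=1/2$ and $\omega=\max(w^\nu,t)$ with $t>0$. For some small $\nu_0>0$, $U$ is bounded for the weight $w^{\nu_0}+\delta$. We use Lemma~\ref{l:local}(a) where $w<e^{-L}$ and the boundedness of $\cN(U)$ elsewhere. This gives
\[
\|U\|_{\cX_\omega}\lesssim\|\cN(U)\|_{\cY_\omega}\lesssim e^{\nu L}+(e^{-\nu_0L}+\delta)\|U\|_{\cX_\omega}.
\]
Choose $L$ large and let $t\to0$. Higher derivatives follow by interpolation, and the bound on $\cN(U)$ by Lemma~\ref{l:local}(a).
\end{proof}

Fix an odd function $\psi\in C_c^\infty(\R;\R^2)$ with $\ip\psi{Q'}=1$, and set $\psi_i=\psi(\cdot-x_i)$.

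\begin{lemma}\label{l:border}
Let $\omega$ have slope at most $\nu$. For $f\in\cY_\omega$ there is a unique $V=\cG f\in\cX_\omega$ such that $\cL V-f\in\operatorname{span}(\psi_i)$ and $\ip{\psi_i}V=0$ for all $i$. The norm of $\cG$ is bounded along the sequence, uniformly in $\omega$.
\end{lemma}

\begin{proof}
Write $\cL V=f+\sum\mu_i\psi_i$. Suppose that, along a subsequence, $\|f\|_{\cY_\omega}\to0$ while $\|V\|_{\cX_\omega}+\max|\mu_i|/\omega(x_i)=1$. For any sequence of points $y$, a subsequence of $V(\cdot+y)/\omega(y)$ converges locally to some $V_\infty=O(e^{\nu|x|})$. Lemma~\ref{l:local}(a), with a slightly larger weight and a smaller $s$, lets us pass to the limit in the equation.

If $y$ moves away from all the $x_i$, then $\cL_\infty V_\infty=0$, so $V_\infty=0$. Otherwise we may take $y=x_i$, and then $\cL_QV_\infty=\mu\psi$ and $\ip\psi{V_\infty}=0$. Since $Q$ decays at every rate smaller than $\alpha_\infty$, the function $\dd\cN(Q)V_\infty$ decays exponentially, and so does $V_\infty$. Pairing with $Q'$ gives $\mu=0$, and (ii) gives $V_\infty=0$. Thus $\sup|V|/\omega$ and $\mu_i/\omega(x_i)$ tend to zero, which contradicts Lemma~\ref{l:local}(b). This proves the bound and uniqueness.

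For a fixed wave, the same argument with $|y|\to\infty$ shows that $\cL_\infty-\dd\cN(tU)$, $0\le t\le1$, is bounded below modulo a compact seminorm $\sup_{|x|\le L}|V|$. These operators are semi-Fredholm, and their index is zero at $t=0$. The problem defining $\cG$ has index zero too, so uniqueness implies existence.
\end{proof}

\subsection{Asymptotic behavior of the gaps and of their stiffness}

We split the wave at the middle of each gap. Let $\chi$ be a smooth nondecreasing function, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. For $1\le j<N$ set
\[
\chi_j=\chi\Big(\cdot-\frac{x_j+x_{j+1}}2\Big),\quad U_j=\cL_\infty^{-1}\big(\chi_j\cN(U)\big),\quad T_j=U_j',\quad r_j=\cL T_j,\quad \sigma_j=\ip{r_j}{T_j}.
\]
We also set $\chi_0=1$ and $d_0=+\infty$, so that $U_0=U$, $r_0=0$ and $\sigma_0=0$. Define $w_j^-$ and $w_j^+$ like $w$, using only the points $x_i$ with $i\le j$ and $i>j$ respectively. By Lemmas~\ref{l:local} and~\ref{l:decay},
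\[
U_j=O\big((w_j^+)^\nu\big),\qquad U-U_j=O\big((w_j^-)^\nu\big),\qquad U_j-\sum_{i>j}Q(\cdot-x_i)\to0\ \text{ uniformly}.
\]
Thus $T_j$ translates the pulses to the right of the $j$th gap. Differentiating $\cL_\infty U_j=\chi_j\cN(U)$ gives
\begin{equation}\label{rj}
r_j=\chi_j'\cN(U)+\chi_j\,\dd\cN(U)(U-U_j)'-(1-\chi_j)\,\dd\cN(U)U_j'=O\big((w_j^-w_j^+)^\nu\big).
\end{equation}
The product $w_j^-w_j^+$ equals $e^{-d_j}$ on $[x_j,x_{j+1}]$, and is at most $e^{-d_j-\dist(x,[x_j,x_{j+1}])}$ elsewhere. Since $\ip{BU_j}{T_j}=0$, we obtain for $0\le i<j<N$
\begin{equation}\label{crude}
\ip{r_i}{T_j}=\ip{r_j}{T_i}=O(e^{-\nu(d_i+d_j)}),\qquad \ip{BU_i}{T_j}=-\ip{BU_j}{T_i}=O(e^{-\nu d_j}).
\end{equation}

\begin{proposition}\label{p:gap}
For $1\le j<N$ there is an integer $n_j\ge1$ with $d_j=n_j\pi/k+O(1)$. In particular $\Gamma=O(k^{-2})=O(d_j^2)$. Moreover
\[
|\sigma_j|\asymp e^{-\alpha d_j},\qquad \ip{BU}{T_j}=-\sigma_j\big(\Gamma d_j+O(1+|\Gamma|)\big).
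\]
\end{proposition}

\begin{proof}
We drop the index $j$ and write $U^+=U_j$, $U^-=U-U_j$, $T^\pm=(U^\pm)'$ and $g^\pm=\cL_\infty U^\pm$. Thus $g^+=\chi\cN(U)$ and $g^-=(1-\chi)\cN(U)$. Keeping $g^\pm$ fixed, we consider
\[
\Theta(t,c)=\ip{g^-}{\cL_\infty^{-1}g^+(\cdot-t)},
\]
in which $c$ varies only through $\cL_\infty$. We claim that, at $t=0$ and at the speed of $U$,
\begin{equation}\label{theta}
\p_t\Theta\simeq0,\qquad \p_t^2\Theta\simeq-\sigma,\qquad \p_c\p_t\Theta=-\ip{BU}{T^+},
\end{equation}
where $\simeq$ means equality up to $O(e^{-3\nu d/2})$.

The last identity follows from $\p_c\cL_\infty^{-1}=\cL_\infty^{-1}B\cL_\infty^{-1}$ and $\ip{BU^+}{T^+}=0$. For the other two, Taylor's formula and Lemma~\ref{l:local}(a) give
\begin{align*}
g^--\cN(U^-)-\dd\cN(U^-)U^+&=(1-\chi)\,O\big((w^+)^{2\nu}\big)+\chi\,O\big((w^-w^+)^\nu\big),\\
g^--\cN(U^-)&=(1-\chi)\,O\big((w^-w^+)^\nu\big)+\chi\,O\big((w^-)^{2\nu}\big),\\
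\big(\dd\cN(U)-\dd\cN(U^-)-\dd\cN(U^+)\big)T^+&=O\big((w^-)^\nu(w^+)^{2\nu}\big).
\end{align*}
The same holds with left and right exchanged. We pair the first and third lines with $T^-$, and the second line or its derivative with $T^+$. Each integrand is $O(e^{-\nu d/2}(w^-w^+)^\nu)$, so each integral is $\simeq0$. As $\ip{g^-}{T^-}=\ip{\cN(U^-)}{T^-}=0$, we get
\[
0\simeq\ip{\dd\cN(U^-)U^+}{T^-}=-\ip{T^+}{\cN(U^-)}\simeq-\ip{T^+}{g^-}=\p_t\Theta .
\]
Using $\cL(T^-+T^+)=0$, we get likewise
\begin{align*}
\sigma&=-\ip{(g^+)'}{T^-}+\ip{\dd\cN(U)T^+}{T^-}\\
&\simeq\ip{(\cN(U^+)-g^+)'}{T^-}+\ip{\cN(U^-)'}{T^+}\simeq\ip{(g^-)'}{T^+}=-\p_t^2\Theta .
\end{align*}
This proves \eqref{theta}.

Next we expand $\Theta$. The convolution kernel $G$ of $\cL_\infty^{-1}$ is even and smooth away from $0$. Moving the Fourier contour to $\re p=-b$ gives, for $x\ge1$,
\begin{equation}\label{green}
G(x)=\frac1k\im\big(e^{zx}\mathsf A(z)\big)+O(e^{-3\alpha x}),\qquad \mathsf A(p)=\big((p+\alpha)^2+k^2\big)\cL_\infty(p)^{-1}.
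\end{equation}
The remainder can be differentiated in $x$ and $c$. It contributes $O(e^{-2\nu d})$ to $\Theta$ and to its derivatives. The same is true of the part of the kernel near $0$, because $g^\pm=O(e^{-\nu d})$ near the middle of the gap. Up to such errors,
\[
\p_t\Theta=\frac1k\im\big(e^{z(d+t)}h(z)\big),\qquad h(p)=p\,\hat g^-(p)\cdot\mathsf A(p)\hat g^+(p),
\]
where $\hat g^-(p)=\int e^{-p(x-x_j)}g^-$ and $\hat g^+(p)=\int e^{p(x-x_{j+1})}g^+$.

In the strip $-\frac32\alpha_\infty\le\re p\le-\frac12\alpha_\infty$, both functions $\hat g^\pm$ converge uniformly to $\int e^{px}\cN(Q)$. The matrix $\mathsf A(z)$ is a nonzero multiple of the adjugate of $\cL_\infty(z)$, hence of $(c,1-\beta z^2)^{\otimes2}$. By (iv), $|h(z)|$ is bounded below. We can therefore write
\begin{equation}\label{sine}
\frac1k\im\big(e^{z(d+t)}h(z)\big)=A\,e^{-\alpha(d+t)}\,\frac{\sin k(d+t+\vartheta)}k ,
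\end{equation}
with real functions $A(c)$ and $\vartheta(c)$ that are bounded in $C^1$, and $|A|\gtrsim1$. This is clear if $k(c_\infty)>0$. If $k(c_\infty)=0$, we use that $h$ is holomorphic and real on the real axis. Then $\re h(z)$ and $k^{-1}\im h(z)$ are smooth functions of $(\alpha,k^2,c)$ with uniform bounds, and the first stays away from zero. So $\vartheta=k^{-1}\arctan(\im h(z)/\re h(z))$ and $A=\re h(z)/\cos k\vartheta$ have the required properties.

The first relation in \eqref{theta} now gives $k^{-1}\sin k(d+\vartheta)=O(e^{-\alpha d/4})$. Hence $d+\vartheta=n\pi/k+O(e^{-\alpha d/4})$, and $n\ge1$ because $d\to\infty$. Differentiating \eqref{sine}, we find
\begin{align*}
\p_t^2\Theta&=(-1)^nAe^{-\alpha d}\big(1+O(e^{-\alpha d/4})\big),\\
\p_c\p_t\Theta&=(-1)^nAe^{-\alpha d}\big(-\Gamma(d+\vartheta)+\dot\vartheta+o(1)\big).
\end{align*}
Together with \eqref{theta}, this proves the proposition.
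\end{proof}

The gaps may have very different lengths, so we also need bounds on $r_i$ with the exact rate $\alpha$.

\begin{lemma}\label{l:sharp}
For $1\le i,j<N$ with $i\ne j$, and for any function $R$,
\[
|\ip{r_i}R|\lesssim e^{-\alpha d_i}\sup\frac{|R|}{w^\nu},\qquad \ip{r_i}{T_j}=O(e^{-\alpha d_i-\alpha d_j/3}).
\]
\end{lemma}

\begin{proof}
Proposition~\ref{p:gap} gives $|\sin kd_i|\lesssim k$. By \eqref{green}, for $|x-y|\ge1$,
\[
|G(x-y)|\lesssim e^{-\alpha|x-y|}\Big(1+\frac{|\sin k(x-y)|}k\Big)\lesssim e^{-\alpha(x-y)}\big(1+|x-x_{i+1}|+|y-x_i|\big).
\]
Convolving with $(1-\chi_i)\cN(U)$ yields $U-U_i=O\big(e^{-\alpha(x-x_i)}(1+|x-x_{i+1}|)\big)$. There is a symmetric bound for $U_i$. Inserting both in \eqref{rj}, we get
\[
|r_i(x)|\lesssim e^{-\alpha d_i}\times\begin{cases}w(x)^{-\alpha/4}&\text{on }[x_i,x_{i+1}],\\ e^{-\frac\alpha2\dist(x,[x_i,x_{i+1}])}&\text{elsewhere.}\end{cases}
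\]
This gives the first estimate. It also gives the second one for $j>i$, since $T_j=O((w_j^+)^\nu)$. For $j<i$ we replace $T_j$ by $T_j-U'=O((w_j^-)^\nu)$, using $\ip{r_i}{U'}=0$.
\end{proof}

\subsection{Asymptotic behavior of the derivative with respect to the speed}

The pairing $\ip{\psi_i}{T_j}$ tends to $1$ if $i>j$ and to $0$ otherwise. Hence $\operatorname{span}(\psi_i)$ has a bounded basis $\phi_0,\dots,\phi_{N-1}$ with $\ip{\phi_i}{T_j}=\delta_{ij}$. Let $\omega\gtrsim w^\nu$ have slope at most $\nu$. For $V\in\cX_\omega$, write $V=\sum a_jT_j+R$ with $a_j=\ip{\phi_j}V$. Applying $\cG$ and pairing with $T_i$ shows that $\cL V=f+\sum\mu_i\phi_i$ is equivalent to
\begin{equation}\label{LS}
R=\cG\Big(f-\sum_ja_jr_j\Big),\qquad \mu_i=\sum_jS_{ij}a_j-\ip f{T_i}+\ip{r_i}{\cG f},
\end{equation}
where $S_{ij}=\ip{r_i}{T_j-\cG r_j}$. The row and the column of index $0$ vanish. Since $r_j=O(e^{-\nu d_j/2}w^\nu)$, Lemmas~\ref{l:border} and~\ref{l:sharp} give
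\begin{equation}\label{S}
S_{ij}=\sigma_i\big(\delta_{ij}+O(e^{-\alpha d_j/3})\big),\qquad 1\le i,j<N .
\end{equation}
In particular, the kernel of $\cL$ in $\cX_\omega$ is spanned by $U'$.

The function $W$ below plays the role of $\p_cU$, and $\xi_j$ that of $\dot d_j$.

\begin{proposition}\label{p:W}
The equation $\cL W=BU$ has a solution
\[
W=-\sum_{j=1}^{N-1}\xi_jT_j+R,\qquad \xi_j=\Gamma d_j+O(1+|\Gamma|)=O(d_j^3),
\]
where $R=O(w^\nu)$ and $R(\cdot+x_i)\to\dot Q$ locally uniformly.
\end{proposition}

\begin{proof}
Use \eqref{LS} with $f=BU$, $\mu=0$, $a_0=0$ and $a_j=-\xi_j$. The equation of index $0$ holds because $\ip{BU}{U'}=0$. By Lemma~\ref{l:sharp}, $\ip{r_i}{\cG BU}=O(|\sigma_i|)$. With Proposition~\ref{p:gap} and \eqref{S}, the other equations become
\[
\xi_i+\sum_jO(e^{-\alpha d_j/3})\,\xi_j=\Gamma d_i+O(1+|\Gamma|).
\]
This system is invertible. Multiplying by $e^{-\alpha d_i/3}$ and summing gives $\sum_je^{-\alpha d_j/3}|\xi_j|\to0$, and the formula for $\xi_i$ follows. It also follows that $R=\cG BU+o(1)w^\nu$. Any local limit $R_\infty$ of $R(\cdot+x_i)$ is bounded and satisfies $\cL_QR_\infty-BQ\in\R\psi$ and $\ip\psi{R_\infty}=0$. The even function $\dot Q$ has the same properties. As in Lemma~\ref{l:border}, $R_\infty=\dot Q$.
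\end{proof}

\section{Asymptotic expansion of the spectral problem}\label{s:spec}

\subsection{Reduction to a matrix problem}

\begin{notation}
The $j$th gap is \emph{long} if $\lim d_j/D>0$. Let $J$ consist of $0$ and of the indices of the long gaps, and let $d\asymp D$ be the length of the shortest long gap. We fix $s=5/2$ and set
\[
\omega(x)=e^{\frac14\alpha_\infty\dist(x,[0,x_N])},\qquad \theta_+=\chi(\cdot-x_N),\qquad\theta_-=\chi(-\,\cdot),\qquad \rho=e^{-\alpha d/8}.
\]
A quantity is \emph{negligible} if it is $O(e^{-D/C})$ for some $C>0$. For $j\in J$, factors $e^{o(D)}$ can be absorbed in $O(e^{-\nu d_j})$.
\end{notation}

We first eliminate the other gaps.

\begin{lemma}\label{l:soft}
For $f\in\cY_{\omega^{\pm1}}$ and $a\in\C^J$, the problem
\begin{equation}\label{soft}
\cL V=f+\sum_{j\in J}\mu_j\phi_j,\qquad \ip{\phi_j}V=a_j\quad(j\in J)
\end{equation}
has a unique solution $(V,\mu)\in\cX_{\omega^{\pm1}}\times\C^J$. The solution operator has norm at most $e^{o(D)}$.
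\end{lemma}

\begin{proof}
In \eqref{LS} we must solve the equations $\mu_i=0$, $i\notin J$, for the unknowns $a_j$, $j\notin J$. By \eqref{S} their matrix is invertible, with inverse of size $\max_{i\notin J}e^{\alpha d_i}=e^{o(D)}$.
\end{proof}

The next lemma describes the two long waves that leave the pulses, one on each side.

\begin{lemma}\label{l:P}
The operator $P(\lambda)=(\lambda+\cL_\infty B\p_x)^{-1}$, defined for $\re\lambda>0$, extends holomorphically to $|\lambda|\le1/D$ as an operator from $\cY_{1/\omega}$ to $\cY_\omega$. It has the form
\[
P(\lambda)g=\sum_\pm\theta_\pm e^{p_\pm(\lambda)x}P_\pm(\lambda)g+P_\loc(\lambda)g .
\]
Here $P_\pm:\cY_{1/\omega}\to\C^2$ and $P_\loc:\cY_{1/\omega}\to\cY_{1/\omega}$ are holomorphic with norm $O(D)$, and $\mp\re p_\pm(\lambda)\asymp\re\lambda$. Finally, $P(0)\cL_\infty Y'=BY$ if $Y$ is smooth and $Y=O(1/\omega)$.
\end{lemma}

\begin{proof}
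The eigenvalues of $\cL_\infty(p)B$ are $-c\pm\sqrt{\Delta(p)}$. Near $p=0$ they are distinct and have holomorphic eigenprojections. For small $\lambda$, the poles of $(\lambda+p\cL_\infty(p)B)^{-1}$ in $|\re p|\le\alpha/2$ are therefore the solutions
\[
p_\pm(\lambda)=\frac\lambda{c\mp1}+O(\lambda^3)\qquad\text{of}\qquad\lambda=p\big(c\mp\sqrt{\Delta(p)}\big).
\]
They are imaginary when $\lambda$ is imaginary. Since $0<c<1$, the assertion on their real parts follows.

The polar parts are $\Pi_\pm(\lambda)/(p-p_\pm)$, with $\Pi_\pm$ holomorphic. For $\re\lambda>0$ they act as
\[
\int_{-\infty}^xe^{p_+(x-y)}\Pi_+g(y)\,\dd y\qquad\text{and}\qquad-\int_x^\infty e^{p_-(x-y)}\Pi_-g(y)\,\dd y .
\]
These expressions continue holomorphically and have the stated form, because $|p_\pm|x_N=O(1)$. The rest of the symbol is holomorphic in the strip. Its entries have order at most $0$, and its lower left entry has order at most $-1$. It is thus bounded on $\cY_{1/\omega}$. The last assertion is the value at $\lambda=0$ of the identity $P(\lambda)(\lambda+\cL_\infty B\p_x)BY=BY$.
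\end{proof}

Given $a\in\C^J$, we couple \eqref{soft} with
\begin{equation}\label{out}
f=-\lambda P(\lambda)g,\qquad g=\dd\cN(U)V+\sum_{j\in J}\mu_j\phi_j .
\end{equation}
The operator $\dd\cN(U)$ is bounded from $\cX_\omega$ to $\cY_{1/\omega}$. A Neumann series solves \eqref{soft}--\eqref{out} uniquely for $\lambda$ in a disc of radius $e^{-o(D)}$, which is much larger than $\rho$. The solution is linear in $a$, holomorphic in $\lambda$, and of size $e^{o(D)}|a|$. We define the \emph{reduced matrix} by
\[
F(\lambda)a=\mu .
\]
We have $\cL_\infty V=f+g$ and $(\lambda+\cL_\infty B\p_x)f=-\lambda g$. Since $\cL_\infty$ is injective, it follows that
\begin{equation}\label{flux}
\lambda V=-Bf' .
\end{equation}
Applying $\cL_\infty^{-1}$ to $f+g$ also gives
\begin{equation}\label{split}
V=\sum_\pm\theta_\pm e^{p_\pm x}V_\pm+V_\loc ,
\end{equation}
where $V_\pm\in\C^2$ and $V_\loc\in\cX_{1/\omega}$ are holomorphic and of size $e^{o(D)}|a|$.

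\begin{proposition}\label{p:F}
Let $|\lambda|\le\rho$.
\begin{enumerate}[label=(\alph*)]
\item If $\re\lambda>0$ and $\det F(\lambda)=0$, then $U$ is spectrally unstable.
\item If $\lambda$ is imaginary, then $\re(\bar\lambda F(\lambda)a\cdot\bar a)\ge0$. Equality implies $V_+=V_-=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Take $a\ne0$ with $F(\lambda)a=0$. Then $V\ne0$ and $\cL V=f$, so \eqref{flux} is the eigenvalue equation \eqref{evp}. By \eqref{split}, $V$ decays exponentially. Equation \eqref{flux} and the ellipticity used in Lemma~\ref{l:local}(b) give one more derivative at each step, with the same decay.

(b) For $\re\lambda>0$ the functions $V$ and $f$ decay, and \eqref{flux} gives $\re(\bar\lambda\ip f{\bar V})=-\re\ip f{B\bar f'}=0$. Pairing \eqref{soft} with $\bar V$, we obtain
\[
\re(\bar\lambda F(\lambda)a\cdot\bar a)=\re\lambda\,\big(\ip{\cL_\infty V}{\bar V}-\ip{\dd\cN(U)V}{\bar V}\big).
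\]
Fix the wave and let $\re\lambda\downarrow0$. The last pairing stays bounded, while $\ip{\cL_\infty V}{\bar V}\gtrsim\|V\|_{H^{-1/2}}^2$. This proves the inequality. If the limit of $(V_+,V_-)$ is not zero, \eqref{split} shows that $\|V\|_{L^2}^2$ and $\|V\|_{H^{1/2}}^2$ are both comparable to $1/\re\lambda$. By interpolation $\|V\|^2_{H^{-1/2}}\gtrsim1/\re\lambda$, so the limit is positive.
\end{proof}

\subsection{Expansion of the reduced matrix}

For $j\in J$ let $W_j=\chi_jW$, and let $Y_j$ be the solution of \eqref{soft} with $f=BU_j$ and $a=0$. We introduce
\[
M=\dot I(c_\infty)\,\big(N-\max(i,j)\big)_{i,j\in J}.
\]
This is $\dot I(c_\infty)$ times the Gram matrix of the independent vectors $(\mathbf 1_{l>j})_{1\le l\le N}$. By (iii), $M$ is negative definite.

\begin{lemma}\label{l:Y}
For $i,j\in J$ we have, up to errors that are negligible in $\cX_{1/\omega}$,
\begin{equation}\label{WY}
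W_j=-\sum_{l=1}^{N-1}\xi_lT_{\max(l,j)}+\chi_jR,\qquad Y_j=W_j-\sum_{l\in J}\ip{\phi_l}{W_j}T_l .
\end{equation}
Moreover $\ip{BU_i}{W_j}$ and $\ip{BU_i}{Y_j}$ tend to $M_{ij}$.
\end{lemma}

\begin{proof}
For $j=0$, \eqref{WY} follows from Proposition~\ref{p:W} and Lemma~\ref{l:soft}. Let $j\ge1$. The functions $(1-\chi_j)(w_j^+)^\nu$ and $\chi_j(w_j^-)^\nu$ are bounded by $Ce^{-\nu d_j/2}/\omega$. Hence $\chi_jT_l-T_{\max(l,j)}$ and $\chi_jU-U_j$ are negligible. Since $\xi_l=O(D^3)$, this gives the first formula. For the same reason
\[
\cL(\chi_jW)-\chi_j\cL W=(1-\chi_j)\cL(\chi_jW)-\chi_j\cL\big((1-\chi_j)W\big)
\]
is negligible in $\cY_{1/\omega}$. So are $\cL W_j-BU_j$ and the $r_l$ with $l\in J$. Lemma~\ref{l:soft} gives the second formula.

By \eqref{crude}, $\xi_l\ip{BU_i}{T_{\max(l,j)}}$ is either $O(d_l^3e^{-\nu d_l})$ or negligible, and $\ip{BU_i}{T_l}$ is negligible for $l\in J$. Finally $\ip{BU_i}{\chi_jR}\to M_{ij}$ by dominated convergence, since $\ip{BQ}{\dot Q}=\dot I$.
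\end{proof}

\begin{proposition}\label{p:exp}
For $|\lambda|\le2\rho$ we have $F(\lambda)=F_0+\lambda F_1+\lambda^2F_2(\lambda)$, where $F_0$ is real and symmetric, $F_2(\lambda)\to M$ uniformly, and
\[
(F_0)_{ij}=\sigma_i\delta_{ij}+O(e^{-\nu(d_i+d_j)}),\qquad (F_1)_{ij}=O(e^{-\nu d_i}+e^{-\nu d_j}).
\]
Here $e^{-\nu d_0}=0$. Moreover, if $a$ is the $j$th basis vector, then $V_\loc|_{\lambda=0}-T_j$ and $\p_\lambda V_\loc|_{\lambda=0}+Y_j$ are bounded by a negligible multiple of $\omega^{-1/2}$.
\end{proposition}

\begin{proof}
Let $a$ be the $j$th basis vector and write $V=V^0+\lambda V^1+\lambda^2V^2(\lambda)$. By Cauchy's estimates, the three coefficients have size $e^{o(D)}$ in $\cX_\omega$. Lemma~\ref{l:soft}, applied to $V^0-T_j$, gives
\[
V^0=T_j+O(e^{-\nu d_j}/\omega).
\]
The function $V^1$ solves \eqref{soft} with $a=0$ and source
\[
-P(0)\cL_\infty V^0=-BU_j-P(0)\cL_\infty(V^0-T_j).
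\]
Therefore
\[
V^1=-Y_j+O(e^{-\nu d_j}\omega),\qquad V_\pm|_{\lambda=0}=0,\qquad \p_\lambda V_\pm|_{\lambda=0}=O(e^{-\nu d_j}).
\]
Thus $\p_\lambda V_\loc|_{\lambda=0}+Y_j$ is both $O(e^{-\nu d_j}\omega)$ and $O(e^{o(D)}/\omega)$. The geometric mean of these bounds, with exponents $1/4$ and $3/4$, gives the last assertion.

Pairing \eqref{soft} with $T_i=U_i'$ and using \eqref{flux}, we find
\[
F_{ij}(\lambda)=\ip{r_i}V-\lambda\ip{BU_i}V .
\]
The three estimates now follow from \eqref{rj}, \eqref{crude} and Lemma~\ref{l:Y}. The matrix $F_0$ is symmetric because it represents the form $\ip{\cL\,\cdot}{\cdot}$ on the real functions $V^0$.
\end{proof}

\subsection{Conclusion when a long gap has positive stiffness}

\begin{proposition}\label{p:pos}
If $\sigma_j>0$ along the sequence for some $j\in J$, then $U$ is eventually spectrally unstable.
\end{proposition}

\begin{proof}
Let $F^\flat(\lambda)=\diag(\sigma_i)_{i\in J}+\lambda^2M$. The largest eigenvalue of $(-M)^{-1}\diag(\sigma_i)$ lies between $C^{-1}e^{-\alpha D}$ and $Ce^{-\alpha d}$. Hence $\det F^\flat$ has a zero in
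\[
\Sigma=\{e^{-\alpha D}<|\lambda|<\rho,\ |\arg\lambda|<\pi/4\}.
\]
Set $E=\diag(E_i)$ with $E_i=(|\sigma_i|+|\lambda|^2)^{1/2}$. For $i\ne0$ we have $e^{-\nu d_i}=o(|\sigma_i|^{1/2})$. Proposition~\ref{p:exp} therefore gives $E^{-1}(F-F^\flat)E^{-1}\to0$ uniformly on $\p\Sigma$.

We check that $E^{-1}F^\flat E^{-1}$ has a bounded inverse on $\p\Sigma$. On the outer arc it equals $(\lambda/|\lambda|)^2M+o(1)$. On the inner arc it is, up to $o(1)$, diagonal with entries $(\lambda/|\lambda|)^2M_{00}$ and $\pm1$. On the two rays $\lambda^2$ is imaginary. If $F^\flat a=Ey$ there, the imaginary part of $F^\flat a\cdot\bar a$ gives $|\lambda|^2|a|^2\lesssim|Ea|\,|y|$. The $i$th equation gives $E_i|a_i|\lesssim|y|+|\lambda|\,|a|$. Together they yield $|Ea|\lesssim|y|$.

It follows that $F^\flat+t(F-F^\flat)$ is invertible on $\p\Sigma$ for $0\le t\le1$. By the argument principle $\det F$ has a zero in $\Sigma$, and Proposition~\ref{p:F}(a) applies.
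\end{proof}

\subsection{Conclusion when all long gaps have negative stiffness}

In this case all the zeros of $\det F^\flat$ are imaginary. To show that some zero of $\det F$ is not, we use a corrected center of mass. Define
\[
\Phi_0(x)=(x,0)-t_0B\int_{-\infty}^xW,\qquad \Phi=\Phi_0-t_1BU,\qquad t_0=\frac{\int\eta}{\ip{BU}W},\qquad t_1=\frac{\ip{\Phi_0}W}{\ip{BU}W}.
\]
By Lemma~\ref{l:Y}, $\ip{BU}W\to N\dot I(c_\infty)\ne0$. Thus $t_0=O(1)$ and $|\Phi(x)|\lesssim D^C(1+|x|)$.

\begin{lemma}\label{l:orth}
We have $\ip\Phi{U'}=\ip\Phi W=0$. Moreover $\ip\Phi V=0$ for every solution $V\in\cX_{1/\omega}$ of \eqref{evp} with $\lambda\ne0$.
\end{lemma}

\begin{proof}
We have $\ip\Phi{U'}=-\int\eta+t_0\ip{BW}U=0$, and $\ip\Phi W=0$ by the choice of $t_1$. Integrating \eqref{evp} gives $\int V=0$. Pairing it with $BU$ gives $\lambda\ip{BU}V=\ip{U'}{\cL V}=0$. Finally $B\Phi_0'=(0,1)-t_0W$, so by \eqref{sym}
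\[
\lambda\ip{\Phi_0}V=\ip{(0,1)-t_0W}{\cL V}=\ip{(-c,1)+(1-t_0)BU}V=0 .\qedhere
\]
\end{proof}

\begin{lemma}\label{l:big}
If the $j$th gap is long, then $|\ip\Phi{W_j}|\gtrsim D$.
\end{lemma}

\begin{proof}
Set $\gamma=\dot m+\Gamma m$, evaluated at $c$. By (v),
\[
|\gamma|=\frac{|2k^2\dot m-m\,\p_c(k^2)|}{2k^2}\gtrsim k^{-2}\gtrsim1+|\Gamma| .
\]
Let $j\in J$. The integral of the first component of $U_l$ is $(N-l)m+o(1)$. By \eqref{WY}, Proposition~\ref{p:W} and an integration by parts,
\begin{align*}
\ip{(x,0)}{W_j}&=\sum_l\xi_l\big(N-\max(l,j)\big)\big(m+o(1)\big)+\sum_{i>j}x_i\big(\dot m+o(1)\big)+O(1)\\
&=\gamma\sum_{i>j}x_i+o(|\gamma|D).
\end{align*}
Here we used $\sum_ld_l(N-\max(l,j))=\sum_{i>j}x_i$.

Next let $(y_1,y_2)=\int_{-\infty}^xW=-\sum\xi_lU_l+\int_{-\infty}^xR$. This vector is $O(1)$ at $+\infty$ and near the middle of each long gap. Hence
\[
\Big\langle B\int_{-\infty}^xW,\ W_j\Big\rangle=\int\chi_j\,(y_1y_2)'=O(1).
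\]
So $\ip{\Phi_0}{W_j}=\gamma\sum_{i>j}x_i+o(|\gamma|D)$. For $j=0$ this gives $t_1\dot I=\gamma\bar x+o(|\gamma|D)$, where $\bar x$ is the mean of the $x_i$. Since $\ip{BU}{W_j}=(N-j)\dot I+o(1)$, we conclude that
\[
\ip\Phi{W_j}=\gamma\sum_{i>j}(x_i-\bar x)+o(|\gamma|D).
\]
For $j\ge1$ the sum equals $\frac1N\sum_{l\le j<i}(x_i-x_l)$, which is at least $d_j/2$.
\end{proof}

\begin{proposition}\label{p:neg}
If $\sigma_j<0$ along the sequence for all $j\in J\setminus\{0\}$, then $U$ is eventually spectrally unstable.
\end{proposition}

\begin{proof}
Suppose that a subsequence consists of waves that are not spectrally unstable. By Proposition~\ref{p:F}(a), $F(\lambda)$ is then invertible for $|\lambda|\le\rho$, $\re\lambda>0$.

We first locate the poles of $F^{-1}$. By Proposition~\ref{p:exp}, $F_0$ is negative semidefinite. By Cauchy's estimates, $\p_\lambda(\lambda F_2)\to M$ uniformly for $|\lambda|\le\rho$. For $\lambda\neq0$ with imaginary part $\tau$, we deduce
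\[
\re\frac{F(\lambda)a\cdot\bar a}\lambda=\re\big((F_1+i\tau F_2(i\tau))a\cdot\bar a\big)+\re\lambda\,\Big(\frac{F_0a\cdot\bar a}{|\lambda|^2}+Ma\cdot\bar a+o(|a|^2)\Big).
\]
The first term on the right is nonnegative, by Proposition~\ref{p:F}(b) when $\tau\ne0$ and by continuity when $\tau=0$. For $\re\lambda<0$ the second term is at least $|\re\lambda|\,|a|^2/C$. Therefore
\[
\|F(\lambda)^{-1}\|\lesssim\frac1{|\lambda|\,|\re\lambda|}\qquad\text{for }|\lambda|\le\rho,\ \re\lambda<0 .
\]
All the poles of $F^{-1}$ in the disc are thus imaginary. The nonzero ones are simple, and the pole at $0$ has order at most two.

Define a holomorphic row vector by $\Lambda(\lambda)a=\ip\Phi{V_\loc}$. It has size $e^{o(D)}$. We claim that $\Xi=\Lambda F^{-1}$ has no pole in the disc.

At a nonzero pole $\lambda$, the range of the residue of $F^{-1}$ lies in $\ker F(\lambda)$. For $a$ in this kernel, Proposition~\ref{p:F}(b) gives $V_\pm=0$. Then $V=V_\loc$ is a decaying solution of \eqref{evp}, and $\Lambda(\lambda)a=0$ by Lemma~\ref{l:orth}. So $\Xi$ is regular there.

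Near $0$, fix $\mu\in\C^J$ and take $a=F(\lambda)^{-1}\mu$. Then $V=\lambda^{-2}X_0+\lambda^{-1}X_1+O(1)$ in $\cX_\omega$. The singular terms of \eqref{soft}--\eqref{out} give
\[
\cL X_0=0,\qquad \cL X_1=-P(0)\cL_\infty X_0 .
\]
Hence $X_0=tU'$ for some $t$, then $\cL X_1=-tBU$, and so $X_1\in\operatorname{span}(U',W)$. Both functions decay. Thus $V_\pm$ are regular at $0$, and $V_\loc$ has the same singular part as $V$. By Lemma~\ref{l:orth}, $\Phi$ annihilates this singular part. The claim is proved.

On $|\lambda|=\rho$ we have $F=\lambda^2(M+o(1))$. By the maximum principle and Cauchy's estimate, $|\Xi(0)|+|\p_\lambda\Xi(0)|\le e^{o(D)}\rho^{-3}=e^{3\alpha d/8+o(D)}$. On the other hand $F_0$ and $F_1$ are $O(e^{-\nu d})$. It follows that
\[
\Lambda(0)=\Xi(0)F_0\qquad\text{and}\qquad\p_\lambda\Lambda(0)=\p_\lambda\Xi(0)F_0+\Xi(0)F_1
\]
are negligible. By the last part of Proposition~\ref{p:exp}, $\ip\Phi{T_j}$ and $\ip\Phi{Y_j}$ are negligible for all $j\in J$. By \eqref{WY}, so is $\ip\Phi{W_j}$. At least one gap is long, so this contradicts Lemma~\ref{l:big}.
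\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:gen}]
Otherwise there is a sequence as in Notation~\ref{n:seq} with no spectrally unstable term. By Proposition~\ref{p:gap}, $\sigma_j\ne0$ for $j\ge1$, and after extraction each $\sigma_j$ has a constant sign. This contradicts Proposition~\ref{p:pos} or Proposition~\ref{p:neg}.
\end{proof}

\appendix

\section{Proof of the weighted estimates}\label{a:local}

We prove Lemma~\ref{l:local}. A Fourier multiplier whose symbol is classical of order $r$ and holomorphic in $|\re p|\le b'$ maps $C^{s+r}_\omega$ to $C^s_\omega$, provided that the slope of $\omega$ is smaller than $b'$. Indeed, the part of its kernel near $0$ is covered by the usual H\"older estimates, and the rest is smooth and $O(e^{-b'|x|})$. Applying this to the entries of $\cL_\infty(p)^{-1}$ proves (c).

The change of variable $y=(1+\eta(x))\tilde y-1$ turns \eqref{stream} into a uniformly elliptic problem in divergence form on $\R\times(0,1)$. Its matrix $\mathsf a$ is a smooth function of $(\tilde y,\eta,\eta')$. Consider this problem with a source $\operatorname{div}\mathsf f$ and conormal data, both supported in $|x-x_0|\le1$. Choose $b'$ with $b<b'<\pi/(2h_1)$. In the fluid domain, functions that vanish on the bottom satisfy
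\[
\int|\nabla\Psi|^2\ge\Big(\frac\pi{2h_1}\Big)^2\int\Psi^2 .
\]
Testing the equation with $e^{2b'\min(|x-x_0|,L)}\Psi$ and letting $L\to\infty$ therefore bounds $e^{b'|x-x_0|}\Psi$ in $H^1$. Local Schauder estimates turn this into a bound $O(e^{-b'|x-x_0|})$ in $C^{s+1}$. By a partition of unity, $\|\Psi\|_{s+1,\omega}\lesssim\|u\|_{s,\omega}+\|\mathsf f\|_{s,\omega}$ for all weights of slope at most $b$. The Dirichlet problem is treated in the same way. Thus $K(\eta):C^s_\omega\to C^{s+1}_\omega$ is an isomorphism with uniform bounds.

The derivatives of $\Psi$ with respect to $\eta$ solve the same problem, with $\mathsf f$ a sum of pointwise products of derivatives of $\mathsf a$ and of gradients of lower derivatives of $\Psi$. By induction
\[
\|\dd^nK(\eta)[\zeta_1,\dots,\zeta_n]u\|_{s+1,\omega_0\cdots\omega_n}\lesssim\|u\|_{s,\omega_0}\prod_i\|\zeta_i\|_{s+1,\omega_i}
\]
when the slopes add up to at most $b$. With the formula for $\nabla H$, this proves (a).

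For (b), let $V=(\zeta,v)$ and $f=(\cL_\infty-\dd\cN(U))V$. The second component is $f_2=K(\eta)v+\dd K(\eta)[\zeta]u-c\zeta$, so
\[
\|v\|_{s,\omega}\lesssim\|f_2\|_{s+1,\omega}+\|\zeta\|_{s+1,\omega}.
\]
The first component is $-\beta(1+\eta'^2)^{-3/2}\zeta''$, plus terms bounded in $C^s_\omega$ by $\|\zeta\|_{s+1,\omega}+\|v\|_{s,\omega}$. Interpolation in $\zeta$ gives (b).

\section{Properties of the primary wave}\label{a:primary}

\subsection{The limiting equation}

Let $\cM_\kappa=\p_x^4-2\p_x^2+\kappa$ and $\cM=\cM_1=(1-\p_x^2)^2$. Existence and nondegeneracy in the next lemma are known \cite{AT,BCT}. We give a proof that also yields the sign that we need.

\begin{lemma}\label{l:ode}
The equation $\cM v=v^2$ has a positive even solution that decays at every exponential rate smaller than $1$. The kernel of $L=\cM-2v$ in $L^2$ is spanned by $v'$, and $\ip{L^{-1}v}v<0$.
\end{lemma}

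\begin{proof}
Let $C_*=\inf\ip{\cM f}f/\|f\|_{L^3}^2$. By duality, $C_*^{-1}=\sup\ip{\cM^{-1}f}f/\|f\|_{L^{3/2}}^2$. The kernel $\frac14(1+|x|)e^{-|x|}$ of $\cM^{-1}$ is positive, even and decreasing in $|x|$. By the Riesz rearrangement inequality, we may take a maximizing sequence of nonnegative symmetric decreasing functions $f$. The functions $\cM^{-1}f$ are then symmetric decreasing and bounded in $W^{4,3/2}$, hence precompact in $L^3$. So the supremum is attained. A multiple of $f^{1/2}$ is a positive even solution $v$ with $\int v^3=C_*^3$, and its decay follows from the equation. The test function $e^{-x^2/(2l^2)}$ with $l=5/2$ gives
\[
\int v^3\le\frac32\sqrt\pi\,l\Big(1+\frac1{l^2}+\frac3{4l^4}\Big)^3<10.9 .
\]

Set $A_n=\int(v^{(n)})^2$ and $y=v+\frac14xv'$. We have $Lv=-v^2$ and $Ly=v''-v$. The identities $\ip{Ly}v=\ip y{Lv}$ and $\ip{\cM v}v=\int v^3$ give
\[
A_0+A_1=\frac{11}{12}\int v^3<10,\qquad A_0=10A_1+11A_2 .
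\]
We use the sharp inequality $(\int v^3)^4\le\frac{36}{125}A_0^5A_1$ of Sz.-Nagy \cite{Nagy}, which is an equality for $\operatorname{sech}^2$. With $t=A_1/A_0$ it yields $(12/11)^4\le28.8\,t(1+t)^{-6}$. The left side exceeds $1.41$, while the right side is less than $1.31$ for $t\le1/15$. Hence $t>1/15$ and $A_0<75/8$.

The positive operator $\mathsf K=2\cM^{-1/2}v\cM^{-1/2}$ has eigenvalues $2$ and $1$, with eigenfunctions $\cM^{1/2}v$ and $\cM^{1/2}v'$. The kernel of $\cM^{-1}$ has squared $L^2$ norm $5/32$, so Young's inequality gives
\[
\operatorname{Tr}\mathsf K^2\le\frac58A_0<\frac{375}{64}<5+\Big(\frac{14}{15}\Big)^2 .
\]
All the other eigenvalues of $\mathsf K$, counted with multiplicity, are therefore smaller than $14/15$. Since $L=\cM^{1/2}(1-\mathsf K)\cM^{1/2}$, the kernel of $L$ is spanned by $v'$, and $L^{-1}\le15\cM^{-1}$ on even functions. By Plancherel's theorem, $\ip{\cM^{-1}v''}{v''}\le A_1/4$. Using $v=v''-Ly$ and $A_0\ge10A_1$, we conclude that
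\[
\ip{L^{-1}v}v=\ip{L^{-1}v''}{v''}-\ip y{v''+v}\le\frac{15}4A_1+\frac98A_1-\frac78A_0<0 .\qedhere
\]
\end{proof}

By the implicit function theorem, $v$ continues to a smooth family $v_\kappa$ of nondegenerate even solutions of \eqref{ode}. At $\kappa=1$ we have $\p_\kappa\int v_\kappa^2=-2\ip{L^{-1}v}v>0$.

\subsection{Verification of Assumption~\ref{A}}

We now prove Theorem~\ref{t:main}. We construct the primary wave by a fixed point argument, as is done for other regimes in \cite{Gro}. Throughout, $\kappa$ lies in a small fixed neighborhood of $1$ and $\ve\to0$.

With the parameters \eqref{param},
\begin{equation}\label{disp}
45\big(\Delta(p)-c^2\big)=p^4-2\ve^2p^2+\kappa\ve^4+O\big((\ve+|p|)^6\big).
\end{equation}
For $\ve=0$ the only imaginary zero is $p=0$, because $\xi\coth\xi<1+\xi^2/3$ for real $\xi\ne0$. Fix $b\in(0,1)$ such that there is no other zero in $|\re p|\le b$. For small $\ve$ this strip contains exactly four zeros. The two corresponding values of $p^2/\ve^2$ are the roots of a real quadratic polynomial, which depends analytically on $(\kappa,\ve^2)$ and equals $X^2-2X+\kappa$ at $\ve=0$. Its discriminant vanishes on a curve $\kappa=\kappa_*(\ve)=1+O(\ve^2)$. For $\kappa\ge\kappa_*$ the zeros are $\pm\alpha\pm ik$, and
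\begin{equation}\label{ak}
\frac{\alpha^2}{\ve^2}\to\frac{\sqrt\kappa+1}2,\qquad\frac{k^2}{\ve^2}\to\frac{\sqrt\kappa-1}2
\end{equation}
in $C^1$ with respect to $\kappa$. This gives (i) for any wave of small amplitude.

Substituting $u=cK(\eta)^{-1}\eta$ in the profile equation gives a scalar equation
\[
\ell(\p_x)\eta=n(\eta),\qquad\ell(p)=(\Delta(p)-c^2)\,p\cot p .
\]
The map $n:C^{s+2}\to C^s$ vanishes to second order and satisfies the estimates of Lemma~\ref{l:local}(a). For constant $\eta$ we have $K(\eta)^{-1}\eta=\eta/(1+\eta)$, so that $n(\eta)=-\frac32c^2\eta^2+O(\eta^3)$. Setting $\eta=-\frac2{135}\ve^4y$, we obtain
\begin{equation}\label{fix}
y=\frac{\ve^4}{45}\,\ell(\p_x)^{-1}\tilde n(y),\qquad\tilde n(y)=-\frac{45\cdot135}{2\ve^8}\,n\Big(-\frac{2\ve^4}{135}y\Big).
\end{equation}
We take $s=1/2$ and $\omega=e^{-3\ve|x|/4}$, and work in the space $Z_\ve$ with norm $\sup|y|/\omega+\ve^{-1}\|y'\|_{s+1,\omega}$.

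Let $\cM_{\kappa,\ve}$ be $\cM_\kappa$ with $\p_x$ replaced by $\ve^{-1}\p_x$. Its inverse is uniformly bounded from the functions with $\sup|f|/\omega<\infty$ to $Z_\ve$. By \eqref{disp}, in $|\re p|\le0.9\,\ve$ the symbol of $\frac{\ve^4}{45}\ell^{-1}-\cM_{\kappa,\ve}^{-1}$ has $j$th derivative $O(\ve^4(\ve+|p|)^{-2-j})$. The same holds for its $\kappa$-derivative. A dyadic decomposition in frequency shows that both operators are $O(\ve^2)$ from $C^s_\omega$ to $Z_\ve$.

For $y$ bounded in $Z_\ve$ and any $x_0$, the function $y-y(x_0)$ has norm $O(\ve\,\omega(x_0))$ in $C^{s+2}$ with weight $e^{b|x-x_0|/2}$. Comparing $\dd^2n(0)[y,y]$ near $x_0$ with its value on the constant $y(x_0)$, we find
\[
\tilde n(y)=y^2+O(\ve)\quad\text{in }C^s_{\omega^2}.
\]
This holds on bounded sets, together with the first derivatives in $y$ and $\kappa$. In the same way $u=-\frac2{135}\ve^4(y+O(\ve))$ in $C^s_\omega$.

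Equation \eqref{fix} is thus an $O(\ve)$ perturbation, in $C^1$, of $y=\cM_{\kappa,\ve}^{-1}y^2$. The linearization of the latter at $v_\kappa(\ve\,\cdot)$ is $1-\mathsf T$, with $\mathsf T=2\cM_{\kappa,\ve}^{-1}v_\kappa(\ve\,\cdot)$. By Lemma~\ref{l:ode} and scaling, it has a uniformly bounded inverse on even functions for the weighted supremum norm. The identity $(1-\mathsf T)^{-1}=1+\mathsf T(1-\mathsf T)^{-1}$ gives the same bound in $Z_\ve$. The contraction principle then provides a locally unique even solution
\[
y=v_\kappa(\ve\,\cdot)+O(\ve)\quad\text{in }Z_\ve,
\]
and this estimate can be differentiated once in $\kappa$. It defines $Q_c$.

Without the parity restriction, $1-\mathsf T$ is uniformly bounded below on a complement of its one-dimensional kernel. The kernel of the perturbed linearization thus has dimension at most one. Every exponentially decaying element of the kernel in (ii) decays at all rates smaller than $\alpha$, by Lemma~\ref{l:local}, so its first component lies in $Z_\ve$. This proves (ii).

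Next, in $C^1$ with respect to $\kappa$,
\[
m=-\frac{2\ve^3}{135}\Big(\int v_\kappa+O(\ve)\Big),\qquad I=\frac{4\ve^7}{135^2}\Big(\int v_\kappa^2+O(\ve)\Big).
\]
Since $\kappa$ decreases with $c$, Lemma~\ref{l:ode} gives (iii). By \eqref{ak}, $\ve^{-5}(2k^2\p_\kappa m-m\,\p_\kappa k^2)$ converges uniformly, and its limit at $\kappa=1$ is $\frac1{270}\int v\ne0$. This gives (v).

Finally, eliminating $u$ from \eqref{steady} and using $\Delta(z)=c^2$ shows that the quantity in (iv) equals $c\int e^{zx}n(q_c)$. The integral $\ve\int e^{zx}\tilde n(y)$ converges uniformly in $\kappa$, and its limit at $\kappa=1$ is $\int e^{-x}v^2>0$. This gives (iv). Choosing first $\kappa_0$ close to $1$ and then $\ve_0$ small completes the proof of Theorem~\ref{t:main}.

\end{document}
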